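# Matrix Weights and the Spectrum of Elliptic Calogero–Moser Systems over the Complex Field

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Hamiltonians of an elliptic Calogero–Moser system are studied in $L^2$ of the complex torus on which they are defined. In an explicit range of couplings, which for Weyl groups contains all $g\le0$, they have exactly one extension to strongly commuting normal operators, and the spectrum is discrete. The eigenfunctions are the monodromy-invariant sesquilinear combinations of holomorphic solutions. This gives, for these systems and in every rank, the self-adjointness and discreteness conjectured by Etingof, Frenkel and Kazhdan. The local ingredient is a unitary Fourier transform attached to an arbitrary finite complex reflection group.

## 1 Introduction

The Hamiltonians of a quantum Hitchin system are commuting holomorphic differential operators on a moduli space of bundles. Their formal adjoints are antiholomorphic and so commute with them. Following proposals of Langlands and Teschner [23], Etingof, Frenkel and Kazhdan [11] conjectured that the resulting algebra has a natural self-adjoint realization in $L^2$ with discrete spectrum. The eigenfunctions should be the single-valued solutions of the eigenvalue equations.

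They proved this for $GL_1$, and for $PGL_2$ on the projective line with four marked points (compare [2]). They later obtained most of their conjectures for $PGL_2$ on the line with any number of points [12]. We know of no case of semisimple rank greater than one.

This paper treats the elliptic Calogero–Moser systems of every rank. In type $A$ these are the Hitchin systems of bundles on an elliptic curve with a line chosen in one fibre [17], and half-densities correspond to the coupling $g=-\frac14$. The question has the same meaning in the other types. We do not treat Hecke operators or the description of the spectrum by opers. We use an explicit domain instead of the maximal one of [11], and show that no other commuting normal realization exists.

The method comes from Dunkl's matrix weight for dihedral groups [7], which Shelley-Abrahamson extended to Coxeter groups [22]. That weight has the form $L^*ML$. Here $L$ solves a first-order system with simple poles on the walls, and the constant matrix $M$ is fixed by a boundary condition there. The exponents of $L$ decide integrability. Over the complex field the boundary condition becomes single-valuedness. Our Gaussian, our Fourier kernel and the eigenfunctions themselves all have this form.

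For real groups there is the Dunkl transform on the real form [6]. Over the complex field, transforms of our kind are known in rank one [19, 21]. The idea of generating a Hilbert space from one distinguished vector is taken from Gaiotto [15]; see also [14].

Section 2 finds the exponents at the walls and justifies integration by parts. Section 3 constructs the Gaussian, and Section 4 derives the Fourier transform from it. Section 5 contains an a priori estimate. In Section 6 the local transforms are assembled on the torus.

Let $W$ be a finite unitary group on $V=\mathbb C^n$ generated by reflections $s$, with mirrors $\alpha_s=0$. Let $V^\circ$ be the complement of the mirrors. The pairing of $V$ with $V^*$ is $\langle x,\xi\rangle$, and $\bar x\in V^*$ is defined by the Hermitian product. Put $\alpha_s^\vee=\bar\alpha_s\in V$. For a class function $k$ on the reflections, the Dunkl operators

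$$D_y=\partial_y-\sum_sk_s\frac{\alpha_s(y)}{\alpha_s}\,s,\qquad y\in V,$$

commute [8]. We have removed their scalar term by a gauge transformation. For $q\in\mathbb C[V^*]$ let $\nabla_q$ be the differential operator which agrees with $q(D)$ on invariant functions. Thus $\nabla_1=1$, $w\nabla_qw^{-1}=\nabla_{wq}$, and

$$\partial_y\nabla_q=\nabla_{yq}+\sum_sk_s\frac{\alpha_s(y)}{\alpha_s}\nabla_{sq}.\tag{1}$$

The operators $\sum f_i\nabla_{q_i}$, with $\sum f_i\otimes q_i\in\mathbb C[V\times V^*]^W$, form the spherical Cherednik algebra $A=A(W,k)$ [13]. For invariant $P$ the operators $L_P=\nabla_P$ are the rational Calogero–Moser Hamiltonians.

Write $T^t$ for the formal transpose of a holomorphic operator with respect to Lebesgue measure, and $T^*=\overline{T^t}$ for its formal adjoint. Put

$$k'_s=-\det(s)\,k_{s^{-1}},\qquad k^*_s=\overline{k_{s^{-1}}}.$$

The transpose of $D_y$ is $-D_y$ with parameter $k'$, so $A(W,k)^t=A(W,k')$. We impose two conditions.

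**(U)** $A(W,k')=A(W,k^*)$.

**(P)** Let $S$ be an intersection of mirrors, of codimension $c$, with pointwise stabilizer $W_S$. Then every eigenvalue $\gamma$ of $Z_S=\sum_{s\in W_S}k_ss$ on $\operatorname{Sym}^d(S^\perp)$, $d\ge0$, satisfies $\operatorname{Re}(d+\gamma)>-c/2$.

Condition (U) holds on the real form $\overline{k_s}=-\det(s)^{-1}k_s$ of the parameter space, and (P) holds for all small $k$. Larger ranges for real groups are given in Proposition 12.

Now let $X=V/\Gamma$ be a compact torus on which $W$ acts, and let $X^\circ$ be the complement of the mirrors in $X$. Let $W_x$ be the group generated by the reflections fixing $x$. Let $P_1,\dots,P_n$ be basic invariants on $V^*$, of degrees $d_j$.

An *elliptic Calogero–Moser system* is a family of commuting $W$-invariant holomorphic operators $L_j=P_j(\partial)+(\text{lower order})$ on $X^\circ$ with the following local form. Near each $x$, every $L_j$ is a combination of elements of $A(W_x,k)$ with holomorphic $W_x$-invariant coefficients. The parameter $k$ is $W$-invariant and constant along each mirror.

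Such systems exist for all crystallographic complex reflection groups [10]. For a Weyl group acting on $E\otimes Q^\vee$, with $E$ an elliptic curve, they are the systems [3] containing

$$\Delta-\sum_{\alpha>0}g_\alpha(\alpha,\alpha)\,\wp(\alpha(x)),\qquad g_\alpha=k_\alpha(k_\alpha-1).$$

On $X$, or on $V$ with $L_j=L_{P_j}$, the equations

$$L_j\phi=\lambda_j\phi,\qquad 1\le j\le n,\tag{2}$$

have a basis of local solutions $\phi_i(x,\lambda)$, $1\le i\le|W|$, entire in $\lambda$. Let $\psi_i(x,\lambda)$ be such a basis for the operators $L_j^t$. We consider the functions

$$u(x)=\sum_{i,j}M_{ij}\,\phi_i(x,\lambda)\,\overline{\psi_j(x,\lambda)}.\tag{3}$$

The matrix $M$ is called *invariant* if $u$ continues to a single-valued $W$-invariant function off the mirrors.

**Theorem 1.** *Suppose (U) and (P) hold. There are a unitary map $\mathcal F:L^2(V)^W\to L^2(V^*)^W$ and a dense space $\mathcal S_0$, stable under $A$ and $A^*$, on which*

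$$\mathcal FL_P=P\,\mathcal F,\qquad \mathcal FL_P^*=\overline P\,\mathcal F,\qquad \mathcal Ff=\widehat L_{f(-\cdot)}\,\mathcal F\quad(f\in\mathbb C[V]^W).$$

*Here $\widehat L$ denotes the Hamiltonians on $V^*$ with parameter $\bar k$. The space $\mathcal S_0$ is a core for each operator $\mathcal F^{-1}P\overline Q\mathcal F$ with $P,Q$ invariant. The kernel of $\mathcal F^{-1}$ has the form (3), with $\lambda_j=P_j(\xi)$ and an invariant, locally square-integrable matrix $M(\xi)$.*

**Theorem 2.** *Consider an elliptic Calogero–Moser system whose local parameters satisfy (U) and (P). For a Weyl group it suffices that all $g_\alpha\le0$.*

1. *The $L_j$ on $C_c^\infty(X^\circ)^W$ have exactly one extension to strongly commuting normal operators in $L^2(X)^W$.*
2. *The joint spectrum is the set $\Sigma$ of those $\lambda$ which admit an invariant $M\ne0$. It is infinite and has no finite accumulation point. The eigenspace at $\lambda$ consists of all functions (3) with $M$ invariant, and these eigenspaces span $L^2(X)^W$.*
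3. *Every formally symmetric polynomial in the $L_j$ and $L_j^*$ is essentially self-adjoint on the domain $\mathcal S(X)$ of Section 2.*

## 2 The differential system at the walls

The arguments of this section are local and apply on $V$ and on $X$. Conditions (U) and (P) are assumed from now on.

Let $\mathcal P$ be the sheaf of operators $\sum f_i\nabla_{q_i}$ with holomorphic $f_i$. By (1), near a point $x$ it is stable under

$$T\mapsto\partial_yT-\sum_{s\in W_x}k_s\frac{\alpha_s(y)}{\alpha_s}\,sTs^{-1}.$$

Indeed $(f-sf)/\alpha_s$ is holomorphic for $s\in W_x$, and $1/\alpha_s$ is holomorphic for the other $s$. So $\mathcal P$ contains the sheaf formed from $(W_x,k)$, and comparison of symbols shows that the two are equal. Hence $\mathcal P$ is also defined on $X$ (compare [9]).

Let $\mathcal A$ consist of the $W_x$-invariant germs in $\mathcal P$. It is spanned by $A(W_x,k)$, and on $V$ also by $A$, over the invariant holomorphic germs. The stability just noted gives $\mathcal{PA}\subset\mathcal P$.

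Let $q_1,\dots,q_{|W|}$ be a homogeneous basis of the $W$-harmonic polynomials on $V^*$. They form a basis of $\mathbb C[V^*]$ over the invariants, so by symbols

$$\mathcal P=\bigoplus_i\mathcal O\,\nabla_{q_i}\,\mathbb C[L_1,\dots,L_n].$$

By (1), the equations (2) are therefore equivalent to an integrable system for the vector $F=(\nabla_{q_i}\phi)$:

$$dF=\Big(\Omega(x,\lambda)+\sum_{s\in W_x}k_s\frac{d\alpha_s}{\alpha_s}R_s\Big)F.\tag{4}$$

The $R_s$ are constant matrices, and $\Omega$ is holomorphic in $x$ and polynomial in $\lambda$. We normalize $\phi_i$ and $\psi_i$ at a regular point $x_*$ by $q_j(\partial)\phi_i(x_*)=q_j(\partial)\psi_i(x_*)=\delta_{ij}$.

Blow up all intersections of mirrors in order of increasing dimension [5]. In local coordinates $t$ the mirrors pull back to $t_1\cdots t_l=0$. The divisor $t_i=0$ lies over an intersection of some codimension $c_i$, and the Jacobian is $\prod t_i^{c_i-1}$ times a unit.

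**Lemma 3.** *Let $\phi(x,\lambda)$ solve (2) and be holomorphic in $\lambda$, and let $T\in\mathcal A$. Locally in $(t,\lambda)$ the function $T\phi$ is a finite sum of terms $h(t,\lambda)\,t^\mu(\log t)^m$, with $h$ holomorphic and $\operatorname{Re}\mu_i>-c_i/2$.*

*Proof.* In the coordinates $t$ the system (4) has logarithmic poles, with residues independent of $\lambda$. So the commuting local monodromies have eigenvalues independent of $\lambda$. They therefore have commuting logarithms $2\pi\mathrm iN_i(\lambda)$ which are holomorphic in $\lambda$. A fundamental matrix times $\prod t_i^{-N_i}$ is single-valued and of polynomial growth, hence meromorphic.

This gives the expansion, apart from the bound on $\mu$, for $T'\phi$ with any $T'\in\mathcal P$. The real parts of the exponents are bounded below independently of $T'$, since $T'\phi$ is a holomorphic combination of the entries of $F$.

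Collect terms so that the pairs $(\mu\bmod\mathbb Z^l,m)$ are distinct and no $h$ is divisible by a $t_i$. It then suffices to bound the exponents at a generic point of one divisor, lying over $S$ say.

There write $T\phi=\sum_\mu u_\mu$, where $u_\mu$ is homogeneous of degree $\mu$ along $S^\perp$, up to logarithms. For homogeneous $q\in\operatorname{Sym}(S^\perp)$ form $\nabla_q$ with respect to $W_S$. It lowers this degree by $\deg q$, and $\nabla_qT\in\mathcal P$. By the uniform lower bound, $\nabla_qu_\mu=0$ when $\deg q$ is large.

Suppose $u_\mu\ne0$, and let $d$ be the largest degree in which $q\mapsto\nabla_qu_\mu$ is nonzero. In that degree (1) shows that the Euler operator of $S^\perp$ sends $\nabla_qu_\mu$ to $\nabla_{Z_Sq}u_\mu$. So $\mu-d$ is an eigenvalue of $Z_S$ on $\operatorname{Sym}^d(S^\perp)$, and (P) gives the bound. ∎

Condition (P) also holds for $k^*$, and for the parameter $s\mapsto k_{s^{-1}}$ on $V^*$, because $Z_S$ is replaced by its adjoint or its transpose. By (U), Lemma 3 therefore applies to the $L_j^t$ as well.

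Call a single-valued function *admissible* if near each point of the blow-up it is a finite sum of terms

$$h\,t^\mu\bar t^{\,\nu}(\log t)^m(\log\bar t)^{m'},\qquad h\in C^\infty,\quad\operatorname{Re}\mu_i,\ \operatorname{Re}\nu_i>-c_i/2.$$

By comparing branches we may keep only the terms with $\mu-\nu\in\mathbb Z^l$, and replace both logarithms by $\log|t|$. Admissible functions are locally square-integrable.

Let $\mathcal S$ be the space of invariant functions $u$ such that $TT'^*u$ is admissible for all local sections $T,T'$ of $\mathcal A$. It contains the invariant test functions supported off the mirrors.

By a *coefficient* we mean a function which near each $x$ is a $C^\infty$ function of the basic invariants $z$ of $W_x$. Let $\mathcal B_p$ be the span of the operators $\chi TT'^*$, with $\chi$ a coefficient and $\operatorname{ord}T+\operatorname{ord}T'\le p$. Leibniz' rule reads

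$$T\chi=\sum_\beta\frac{1}{\beta!}(\partial_z^\beta\chi)\,T_\beta,\tag{5}$$

where $T_\beta\in\mathcal A$ is an iterated commutator of $T$ with the $z_i$, of order at most $\operatorname{ord}T-|\beta|$. So $\mathcal B=\bigcup\mathcal B_p$ is a filtered algebra, closed under adjoints, and it preserves $\mathcal S$.

**Proposition 4.** *The local solutions of $L_ju=\lambda_ju$, $L_j^*u=\bar\lambda_ju$ are the functions (3). If $M$ is invariant, then $u\in\mathcal S$.*

*Proof.* The derivatives $q_i(\partial)\overline{q_j(\partial)}u$ satisfy a first-order system, so $u$ is determined by their values $M_{ij}$ at $x_*$. Next, $TT'^*u=\sum M_{ij}\,T\phi_i\,\overline{T'^t\psi_j}$, which is admissible by Lemma 3. ∎

**Lemma 5.** *If $u,v\in\mathcal S$, one of them has compact support, and $b\in\mathcal B$, then $(bu,v)=(u,b^*v)$.*

*Proof.* It suffices to take $b=T\in\mathcal A$ and $u$ supported in a small ball. Off the mirrors,

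$$(Tu\cdot\bar v-u\cdot T^t\bar v)\,dx\,d\bar x=d\omega.$$

Here $\omega$ is an $(n-1,n)$-form made from meromorphic functions and holomorphic derivatives of $u$ and $\bar v$. Such operations do not lower the exponents of $\bar t$, and $d\bar x$ raises them by $c_i-1$. So all exponents of $\bar t_i$ in $\omega$ have real part greater than $-1$.

Let $\delta$ be the product of the local equations of the mirrors. For large $\operatorname{Re}\zeta$,

$$\int|\delta|^{2\zeta}d\omega=-\zeta\int|\delta|^{2\zeta}\frac{d\delta}{\delta}\wedge\omega .$$

The left side is holomorphic for $\operatorname{Re}\zeta>0$ and tends to $(Tu,v)-(u,T^*v)$ as $\zeta\to0^+$.

On the right use a partition of unity on the blow-up, and integrate first over the arguments of the $t_i$. The Fourier coefficient of index $N$ of a smooth function is $O(\prod|t_i|^{|N_i|})$. Hence the average of $h\,t^\mu\bar t^{\,\nu}$ is $O(\prod|t_i|^{2\operatorname{Re}\nu_i})$, whatever the integers $\mu_i-\nu_i$ are. The integral on the right thus continues holomorphically to a neighbourhood of $\operatorname{Re}\zeta\ge0$, and the limit is zero. ∎

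## 3 The Gaussian

We now work on $V$. The following system for $F=(F_w)_{w\in W}$ on $V^\circ\times V^{*\circ}$ treats the two variables alike:

$$dF_w=-d\langle x,w\xi\rangle\,F_w+\sum_sk_s\frac{d\alpha_s(x)}{\alpha_s(x)}F_{sw}+\sum_sk_s\frac{d\langle\alpha_s^\vee,\xi\rangle}{\langle\alpha_s^\vee,\xi\rangle}F_{ws}.\tag{6}$$

It is integrable. In each variable separately it is the eigenvalue problem for commuting Dunkl operators [20]. In the mixed curvature, the term for $s$ from the first sum cancels the term for $w^{-1}sw$ from the second.

For $p\in\mathbb C[V\times V^*]^W$ put

$$\Phi[p]=\sum_wp(x,w\xi)F_w,\qquad\Phi=\Phi[1].$$

Let $\nabla^\vee$, $L^\vee$ and $A^\vee$ refer to the variable $\xi$ and the parameter $s\mapsto k_{s^{-1}}$. Induction with (1) gives

$$\nabla_q\Phi=\sum_wq(-w\xi)F_w,\qquad\nabla^\vee_f\Phi=\sum_wf(-w^{-1}x)F_w .$$

Consequently

$$A\Phi=A^\vee\Phi=\{\Phi[p]\},\qquad L_P\Phi=P(-\xi)\Phi,\qquad L_f^\vee\Phi=f(-x)\Phi.\tag{7}$$

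**Lemma 6.** *Near the set $\{(x,\bar x):x\in V^\circ\}$ there is a single-valued solution of (6) such that*

$$F_w(x,\bar x)=e^{-|x|^2}\big(\delta_{w,1}+O(|x|^{-2})\big)\qquad(|x|\to\infty),$$

*locally uniformly in the direction of $x$. It is unchanged by $(x,\xi)\mapsto(cx,\xi/c)$, and each $\Phi[p]$ is $W$-invariant.*

*Proof.* Near this set, $\operatorname{Re}\langle x,w\xi\rangle<\operatorname{Re}\langle x,\xi\rangle$ for $w\ne1$. Along $r\mapsto(rx,\xi)$ the system is

$$F_w'=-\langle x,w\xi\rangle F_w+r^{-1}\sum_sk_sF_{sw},$$

and the coefficient of $1/r$ has zero diagonal. By standard asymptotic theory [4] there is a unique solution $e^{-r\langle x,\xi\rangle}(\delta_{w,1}+O(1/r))$. It is holomorphic in $(x,\xi)$, with locally uniform error. Every solution which is $O(r^Ne^{-r\langle x,\xi\rangle})$ is a multiple of it. Let $F(x,\xi)$ be its value at $r=1$.

By integrability, a covariant derivative of $F$ with respect to $x$ or $\xi$ again solves the radial equation. It is $O(re^{-r\langle x,\xi\rangle})$. Its component at $w=1$ is $o(e^{-r\langle x,\xi\rangle})$, because the reflection terms involve only the other components. So it vanishes, and $F$ solves (6). The symmetries follow from uniqueness. ∎

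With this solution define

$$\mathcal G[p](x)=\Phi[p](x,\bar x),\qquad\mathcal G=\mathcal G[1],\qquad\mathcal S_0=\{\mathcal G[p]\}.$$

For $k=0$ one has $\mathcal G=e^{-|x|^2}$. Holomorphic operators act on $\mathcal G$ through the first argument of $\Phi$, and antiholomorphic operators through the second.

Under $\xi=\bar x$ the algebra $A^\vee$ is the conjugate of $A(W,k^*)$. So (U) says that $A^*=A^\vee$. Moreover $L_P$ is the same for $k'$ and $k^*$. Indeed, for homogeneous $P$ the difference has degree $-\deg P$ and order less than $\deg P$, and no nonzero element of the algebra has both properties.

Write $P^\sharp(x)=\overline{P(\bar x)}$, and likewise $f^\sharp$. Then (7) gives

$$\mathcal S_0=A\mathcal G=A^*\mathcal G,\qquad L_P^*\mathcal G=P^\sharp\,\mathcal G,\qquad\overline f\,\mathcal G=L_{f^\sharp(-\cdot)}\mathcal G.\tag{8}$$

In particular $\mathcal S_0$ is stable under $A$ and $A^*$.

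The ring $\mathbb C[V\times V^*]^W$ is free of rank $|W|$ over $\mathbb C[V]^W\otimes\mathbb C[V^*]^W$. Choose a homogeneous basis $p_j$ and put $G=\sum_j|\mathcal G[p_j]|$.

**Proposition 7.** *One has $\mathcal S_0\subset\mathcal S$, and $e^{(1-\varepsilon)|x|^2}G\in L^2(V)$ for every $\varepsilon>0$.*

*Proof.* By (7),

$$\Phi=\sum_i\phi_i(x,\lambda)\,c_i(\xi),\qquad\lambda_j=P_j(-\xi),\quad c_i(\xi)=q_i(\partial)\Phi(x_*,\xi).$$

At the regular point $x_*$ every differential operator agrees with an element of $A$. So by (7), $c_i=T^\vee\Phi(x_*,\cdot)$ for some $T^\vee\in A^\vee$. Apply Lemma 3 to $T\phi_i$ in the variable $x$ and to $c_i$ in the variable $\xi$, and set $\xi=\bar x$. Then $T\mathcal G$ is admissible for all $T\in A$, and (8) gives $\mathcal S_0\subset\mathcal S$.

For $|\theta|=1$ and $\varrho=r^2$ put $g_j(\varrho,\theta)=r^{-\deg p_j}\mathcal G[p_j](r\theta)$. The radial equation becomes

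$$\partial_\varrho g=\big(-B(\theta)+\varrho^{-1}C(\theta)\big)g.\tag{9}$$

Here $B$ and $C$ are the matrices, in the basis $p_j$, of the maps $p\mapsto\langle x,\xi\rangle p$ and $p\mapsto\sum k_s\,p(x,s^{-1}\xi)$, evaluated at $(\theta,\bar\theta)$. They are continuous on the whole sphere, mirrors included. Since $G$ is locally square-integrable, (9) shows that $g(1,\cdot)$ is in $L^2$ of the sphere.

Fix any $\theta_0$ on the sphere. Choose $\ell\in(1-\varepsilon,1)$ which is not the real part of an eigenvalue of $B(\theta_0)$. By Lyapunov's lemma there is a Hermitian matrix $H$ with

$$H(\ell-B(\theta_0))+(\ell-B(\theta_0))^*H>0.$$

For $\theta$ near $\theta_0$ and $\varrho\ge\varrho_0$, the vector $y=e^{\ell\varrho}g$ then satisfies $(y^*Hy)'\ge c|y|^2$ and $|y'|\le C|y|$.

For regular $\theta$, Lemma 6 gives $y\to0$. Hence $\int_{\varrho_0}^\infty|y|^2\le C|y(\varrho_0)|^2$, and so $\sup_{\varrho\ge\varrho_0}|y|\le C|y(\varrho_0)|$. Thus

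$$|g(\varrho,\theta)|\le Ce^{-\ell\varrho}|g(1,\theta)|\qquad(\varrho\ge1)$$

for all regular $\theta$ near $\theta_0$. Finitely many such neighbourhoods cover the sphere. ∎

**Proposition 8.** *For every $m\ge0$, the space $\mathcal S_0$ is dense in $L^2(V,(1+|x|)^{2m}dx)^W$.*

*Proof.* Let $u$ be invariant, with $(1+|x|)^{-m}u\in L^2$ and $\int uv=0$ for all $v\in\mathcal S_0$. We show that $u=0$.

By (9), $v(e^\tau x)$ continues analytically in $\tau$. Moving $\tau$ off the real axis costs at most a factor $e^{C|\operatorname{Im}\tau|(1+\varrho)}$ in $|g|$. So by Proposition 7, $\int u(x)v(e^\tau x)\,dx$ is holomorphic in a strip. All its derivatives at $0$ vanish, because $r\partial_r\in A+A^*$ preserves $\mathcal S_0$. Therefore

$$\int u(x/t)\,v(x)\,dx=0\qquad(t>0,\ v\in\mathcal S_0).\tag{10}$$

Write $p=\sum c_jp_j$, with $c_j$ invariant in each variable. Cramer's rule expresses $c_j\cdot\det(p_i(x,w\xi))_{i,w}$ through the values $p(x,w\xi)$. The determinant is a nonzero polynomial. Dividing an entire function by a fixed polynomial costs only a supremum over a unit ball [18, §7.3]. Hence

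$$|\mathcal G[p](x)|\le C(1+|x|)^N\,G(x)\max_w\ \sup_{|\zeta-(x,w\bar x)|\le1}|p(\zeta)|.\tag{11}$$

By Taylor expansion and dominated convergence, (10) and (11) extend to invariant entire $p$ of exponential type.

Let $x_0\in V^\circ$ be a Lebesgue point of $u$, and take

$$p_t(x,\xi)=\sum_{w'\in W}\exp\big(t\langle w'x,\bar x_0\rangle+t\langle x_0,w'\xi\rangle-t^2|x_0|^2\big).$$

The term $w'$ in $e^{-|x|^2}p_t(x,w\bar x)$ has modulus

$$\exp\big(-\tfrac12|w'x-tx_0|^2-\tfrac12|w'wx-tx_0|^2\big),$$

and it is positive when $w=1$. Let $\rho(x)$ be the distance from $x$ to the orbit of $tx_0$. Fix $\eta>0$ so small that the balls of radius $2\eta$ about the points of $Wx_0$ are disjoint and avoid the mirrors.

Where $\rho\le\eta t$, Lemma 6 gives

$$\mathcal G[p_t]=e^{-\rho^2}(1+O(t^{-2}))+O(e^{-\eta^2t^2}).$$

As $t\to\infty$, this region contributes $|W|\pi^nu(x_0)$ to (10).

Where $\rho>\eta t$ we have $|x|\le(1+|x_0|/\eta)\rho$. For small $\varepsilon$, (11) then gives

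$$|\mathcal G[p_t]|\le Ce^{Ct-\eta^2t^2/2}(1+|x|)^Ne^{-\varepsilon|x|^2}\cdot e^{(1-\varepsilon)|x|^2}G .$$

By Proposition 7 and the Cauchy–Schwarz inequality, this contribution tends to zero. So $u(x_0)=0$. ∎

## 4 The Fourier transform

We first show that a normal realization of the $L_j$ always has a kernel of the form (3).

Let $N_j$ be strongly commuting normal operators, on $V$ or on $X$, which extend the $L_j$ on invariant test functions. Then $N_j^*$ acts as $L_j^*$ in the sense of distributions off the mirrors. Since $N_j$ and $N_j^*$ have the same domain, $N_j^*$ extends $L_j^*$, and so $N_j$ acts as $L_j$ in the same sense.

Let $d$ be a common multiple of the $d_j$ and put

$$\Lambda=\sum_j\big(L_j^*L_j+(L_j^*L_j)^{d/d_j}\big),\qquad\sigma(\lambda)=\sum_j\big(|\lambda_j|^2+|\lambda_j|^{2d/d_j}\big).$$

The operator $\Lambda$ has order $2d$ and is elliptic off the mirrors.

**Lemma 9.** *Let $U$ be an isometry from $L^2(\nu)$ to the invariant $L^2$ functions, with $N_jU=U\lambda_j$ for bounded functions $\lambda_j$. Then $Ug(x)=\int J(x,\cdot)g\,d\nu$, where $J$ has the form (3). The $M_{ij}$ lie in $L^2(\nu)$, and $M$ is invariant almost everywhere.*

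*Proof.* By normality $N_j^*U=U\bar\lambda_j$, so $\Lambda^rUg=U(\sigma^rg)$ off the mirrors for all $r$. By elliptic regularity $U$ is continuous into $C^\infty$ there. So evaluation at $x$ is given by a vector $J(x,\cdot)\in L^2(\nu)$, which is smooth, single-valued and invariant in $x$.

It satisfies $L_jJ=\lambda_jJ$ and $L_j^*J=\bar\lambda_jJ$. The proof of Proposition 4 applies to such Hilbert-valued solutions, with $M_{ij}=q_i(\partial)\overline{q_j(\partial)}J(x_*,\cdot)$. ∎

*Proof of Theorem 1.* Lemma 5 holds for $u,v\in\mathcal S_0$ and $b\in A$. To see this, insert a coefficient $\chi(x/R)$ of compact support, with $\chi=1$ near $0$, and let $R\to\infty$. The error terms from (5) tend to zero by Proposition 7.

Holomorphic and antiholomorphic operators commute. So for $T,T'\in A$,

$$(T^*\mathcal G,T'^*\mathcal G)=(T'T^*\mathcal G,\mathcal G)=(T^*T'\mathcal G,\mathcal G)=(T'\mathcal G,T\mathcal G).$$

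Therefore $\Theta(T\mathcal G)=T^*\mathcal G$ is a well-defined antilinear isometry, as in Tomita's construction. By (8) it maps $\mathcal S_0$ onto itself, and by Proposition 8 it extends to an antiunitary operator on $L^2(V)^W$. Define the unitary map $\mathcal F$ by

$$(\mathcal Fu)(\bar x)=\overline{\Theta u(x)}.$$

Suppose $T^*\mathcal G=\widetilde T\mathcal G$ with $T,\widetilde T\in A$. Then

$$\Theta(TT'\mathcal G)=T'^*\widetilde T\mathcal G=\widetilde T\,\Theta(T'\mathcal G).$$

With (8) this gives the first and third identities. The second follows from the first by taking adjoints.

By Proposition 8, $\mathcal F\mathcal S_0=\overline{\mathcal S_0}$ (complex conjugates) is dense in every polynomially weighted space. This is the assertion about cores. It follows that $N_j=\mathcal F^{-1}P_j\mathcal F$ is the adjoint of $L_j^*|_{\mathcal S_0}$, and so $N_j$ extends $L_j$ on test functions. Lemma 9, applied to $\mathcal F^{-1}$ on each ball, gives the kernel. ∎

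## 5 Band-limited functions

Let $\mathcal H_R$ be the space of $u\in L^2(V)^W$ with $\mathcal Fu$ supported in $|\xi|\le R$. In this section $b$ denotes an element of $\mathcal B$ with compactly supported coefficients.

**Lemma 10.** *One has $\mathcal H_R\subset\mathcal S$, and each $b$ is a Hilbert–Schmidt operator on $\mathcal H_R$.*

*Proof.* Insert the expansions of Lemma 3 into the kernel of $\mathcal F^{-1}$. They are locally uniform in $\xi$, and $M$ is square-integrable on $|\xi|\le R$. Integration against $\mathcal Fu$ therefore gives admissible expansions of all $TT'^*u$. For the same reason $bJ$ is square-integrable on $V\times\{|\xi|\le R\}$. ∎

The next estimate replaces elliptic regularity at the walls.

**Proposition 11.** *If $b\in\mathcal B_p$, then for all $u\in\bigcup_R\mathcal H_R$,*

$$\|bu\|\le C_b\,\|(1+|\xi|)^{p+3/4}\mathcal Fu\|.$$

*Proof.* The symbols of $A$ form a finite module over $\mathbb C[V]^W\otimes\mathbb C[V^*]^W$. So there are finitely many $b_i\in AA^*$, of orders at most $m$ say, such that each element of $\mathcal B_p$ is a sum of terms

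$$(\text{coefficient})\cdot b_i\,L_PL_{P'}^*,\qquad\deg P+\deg P'\le p.\tag{12}$$

For $R\ge1$ the operator $L_PL_{P'}^*$ preserves $\mathcal H_R$ and has norm $O(R^p)$ there.

Take a compactly supported coefficient $0\le\chi\le1$ which equals $1$ on the support of $b$. Let $K(R)$ be the largest of the norms of the operators $\chi^mb_i$ on $\mathcal H_R$. It is finite by Lemma 10.

Derivatives of $\chi^{2m}$ of order at most $m$ are $O(\chi^m)$. So by (5), the operator $b_i^*\chi^{2m}b_i\in\mathcal B_{2m}$ has an expression (12) with coefficients $O(\chi^m)$. By Lemma 5, for $u\in\mathcal H_R$,

$$\|\chi^mb_iu\|^2=(b_i^*\chi^{2m}b_iu,u)\le CR^{2m}K(R)\,\|u\|^2 .$$

Hence $K(R)\le CR^{2m}$. By (12) the following statement holds with $\ell=2m$:

> For every $p$, each compactly supported $b\in\mathcal B_p$ has norm $O(R^{p+\ell})$ on $\mathcal H_R$.

Since $\|bu\|^2\le\|b^*bu\|\,\|u\|$ and $b^*b\in\mathcal B_{2p}$, the statement for $\ell$ implies the statement for $\ell/2$. So it holds with $\ell=\frac12$. Decompose $\mathcal Fu$ into dyadic shells and apply the Cauchy–Schwarz inequality. ∎

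## 6 The spectrum

*Proof of Theorem 2.* By Lemma 5, $\Lambda$ is symmetric and nonnegative on $\mathcal S(X)$. We construct its resolvent.

Choose finitely many small balls $U_i$, centred at points $x_i$, whose $W$-translates cover $X$. Write $\operatorname{Av}=\sum_{w\in W}w$. Choose bounded $W_{x_i}$-invariant functions $\eta_i$, compactly supported in $U_i$, with $\sum_i\operatorname{Av}\eta_i=1$. Choose coefficients $\chi_i$, compactly supported in $U_i$, with $\chi_i\eta_i=\eta_i$.

Identify $U_i$ with a ball about $0$ in $V$. Let $\mathcal F_i$ be the transform of Theorem 1 for $(W_{x_i},k)$, and put

$$\Lambda_i=\mathcal F_i^{-1}\,\sigma(P_1,\dots,P_n)\,\mathcal F_i .$$

This is the analogue of $\Lambda$ formed from the rational operators $L_{P_j}$ of $W_{x_i}$. The operator $L_j-L_{P_j}$ lies in $\mathcal A$ and has order less than $d_j$. So by (5),

$$b_i=\Lambda\chi_i-\chi_i\Lambda_i\in\mathcal B_{2d-1}.$$

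Since $\sigma(P(\xi))\ge c|\xi|^{2d}$, Proposition 11 shows that $b_i(\Lambda_i+\tau)^{-1}$ extends to a bounded operator, whose norm tends to $0$ as $\tau\to\infty$. By Lemma 10, $\chi_i(\Lambda_i+\tau)^{-1}$ is a norm limit of Hilbert–Schmidt operators, hence compact. Put

$$G_\tau=\sum_i\operatorname{Av}\chi_i(\Lambda_i+\tau)^{-1}\eta_i,\qquad R_\tau=\sum_i\operatorname{Av}b_i(\Lambda_i+\tau)^{-1}\eta_i .$$

For $f\in L^2(X)^W$, approximate $(\Lambda_i+\tau)^{-1}\eta_if$ by its band-limited truncations $u$. By Lemma 10, $\operatorname{Av}\chi_iu\in\mathcal S(X)$. Passing to the limit shows that $G_\tau f$ lies in the domain of the closure $\overline\Lambda$, and that

$$(\overline\Lambda+\tau)G_\tau=1+R_\tau .$$

For large $\tau$ the right side is invertible. So $\overline\Lambda$ is self-adjoint, with compact resolvent $G_\tau(1+R_\tau)^{-1}$.

On $\mathcal S(X)$ we have $\|L_ju\|^2=\|L_j^*u\|^2\le(\Lambda u,u)$. Hence $L_j$ and $L_j^*$ extend to the domain of $\overline\Lambda$ and remain adjoint to each other there. Let $\overline\Lambda v=\mu v$. For $u\in\mathcal S(X)$,

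$$(L_jv,\Lambda u)=(v,\Lambda L_j^*u)=\mu\,(v,L_j^*u)=\mu\,(L_jv,u).$$

Since $\Lambda$ is essentially self-adjoint, $L_jv$ lies in the same eigenspace. So does $L_j^*v$.

On this finite-dimensional space the operators act as differential operators off the mirrors, so they commute. They are therefore simultaneously diagonalizable, with eigenvalues $\lambda_j$ and $\bar\lambda_j$. By Proposition 4 the joint eigenvectors have the form (3) with $M$ invariant.

Conversely, every such function lies in $\mathcal S(X)$, again by Proposition 4. It is an eigenvector of $\overline\Lambda$ with eigenvalue $\sigma(\lambda)$. Compactness of the resolvent shows that $\Sigma$ is infinite and has no finite accumulation point.

Thus $\mathcal S(X)$ contains an orthonormal basis of joint eigenvectors. Let $T$ be any polynomial in the $L_j$ and $L_j^*$, and let $N$ be the corresponding diagonal normal operator. The closure of $T|_{\mathcal S(X)}$ contains $N$. It is also contained in $(T^*|_{\mathcal S(X)})^*\subset N^{**}=N$. So it equals $N$. This proves part 3, and gives an extension with the spectrum stated in part 2.

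Finally let $(N_j)$ be any strongly commuting normal extension. Decompose $L^2(X)^W$ into cyclic subspaces $L^2(\nu)$, with $\nu$ compactly supported in $\mathbb C^n$. By Lemma 9, $M(\lambda)$ is invariant for $\nu$-almost every $\lambda$. It is nonzero almost everywhere, because $U$ is injective.

So $\nu$ is carried by the countable set $\Sigma$. The $N_j$ then have an orthonormal basis of joint eigenvectors, and by Proposition 4 these are functions (3). Hence the $N_j$ are the operators found above. The assertion about Weyl groups follows from Proposition 12 below. ∎

By Schur's lemma, the eigenspace at $\lambda\in\Sigma$ is a line whenever (2) has irreducible monodromy on $X^\circ/W$.

It remains to check the range of couplings. A number $g\le0$ can be written as $k(k-1)$ with $k\in[0,1]$ or $\operatorname{Re}k=\frac12$.

**Proposition 12.** *If $W$ is a real reflection group and each $k_s$ lies in $[0,1]\cup(\frac12+\mathrm i\mathbb R)$, then (U) and (P) hold.*

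*Proof.* Here $k'=k$, and $k^*_s$ is $k_s$ or $1-k_s$. The algebra $A$ depends only on the numbers $k_s(k_s-1)$ (compare [1]). Indeed, its elements of order at most $m$ form a free $\mathbb C[V]^W$-module, which is determined by its germs at generic points of the mirrors. With normal coordinate $x_1$, these germs are generated by invariant functions, tangential derivatives, $x_1\partial_1$ and $\partial_1^2-k_s(k_s-1)x_1^{-2}$. This proves (U).

The class sums of reflections in $W_S$ are commuting self-adjoint operators, so in (P) we may replace $k$ by its real part. The least eigenvalue of $Z_S$ is then concave in $k$. It suffices to take all $k_s\in\{0,1\}$, and then $Z_S$ is the sum of all reflections of a reflection subgroup.

On an irreducible module $E$ of that subgroup, this sum acts by $\mathbf a_{E\otimes\mathrm{sgn}}-\mathbf a_E$, where $\mathbf a\ge0$ is Lusztig's invariant. If $E$ occurs in the $d$-th symmetric power, then $\mathbf a_E\le d$. For both facts see [16, §§6.5, 9.4]. Hence $\operatorname{Re}(d+\gamma)\ge0$. ∎
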